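# A centro-affine Hadwiger theorem for all representations of SL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the continuous SL(n)-equivariant valuations on convex bodies containing the origin in their interiors, with values in an arbitrary finite-dimensional representation. New tensor valuations appear in every dimension n ≥ 4. We also determine exactly which irreducible representations admit continuous equivariant Minkowski valuations, answering a question of Henkel and Wannerer. Both results rest on a theorem with no invariance hypothesis: smooth valuations, and hence polynomial valuations, are dense in the space of all continuous valuations.

## 1. Introduction

Let $n\ge2$ and $V=\mathbb R^n$, with unit ball $B$. Let $\mathcal K^n$ be the space of convex bodies, and let $\mathcal K^n_o$ consist of those containing $0$ in their interiors. A *valuation* satisfies
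$$\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)$$
whenever $K\cup L$ is convex.

Let $W$ be a finite-dimensional real representation of $\mathrm{SL}(n)$. A *tensor valuation* takes values in $W$. A *Minkowski valuation* takes values in the convex bodies of $W$, with Minkowski addition. Either is *equivariant* if $\mu(gK)=g\mu(K)$ for all $g\in \mathrm{SL}(n)$.

For a non-increasing $\lambda\in\mathbb Z^n$, let $W_\lambda$ be the irreducible rational $\mathrm{GL}(n)$-module of highest weight $\lambda$. Every $W$ is a direct sum of restrictions of such modules. We write $\kappa\equiv\lambda$ if $\kappa-\lambda\in\mathbb Z(1,\dots,1)$, which means that the restrictions to $\mathrm{SL}(n)$ are isomorphic. Put $\varpi_k=(1^k,0^{n-k})$, where exponents denote repetition.

### Previous results

Building on work of Ludwig [L1], Haberl and Parapatits [HP1–HP3] classified the equivariant valuations with values in $\mathrm{Sym}^pV$, and hence in its dual. They assume only measurability on the polytopes in $\mathcal K_o^n$. For $n\geq3$ the examples are constants, moment tensors, and $L_p$ surface tensors of the polar body. Li and Ma [LM] treat contravariant tensors of order at most $n$ without symmetry assumptions, and Zeng and Cheng [ZC] treat covariant symmetric tensors. These two papers require the valuation to be defined on larger classes of polytopes, which already excludes the volume of the polar body.

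Extending Ludwig's theorem [L2], Henkel and Wannerer [HW] showed that $\mathbb R,V,V^*$ are the only irreducible representations with nonzero continuous, equivariant, *translation-invariant* Minkowski valuations. Without translation invariance, they constructed nonzero examples on $\mathcal K_o^n$, with origin-symmetric values, whenever $\lambda\equiv a\varpi_1+b\varpi_{n-1}$. They asked whether this condition is necessary.

Alesker proved that polynomial valuations are dense among rotation-invariant continuous valuations [A1] and among smooth valuations [A2]. I know of no earlier density theorem for arbitrary continuous valuations.

### New results

Call a non-increasing $\kappa\in\mathbb Z^n$ *admissible* if it has no zero entry, $\kappa_2\le1$, and $\kappa_{n-1}\ge-1$. Equivalently,
$$\kappa=(1^k,(-1)^{n-k})+(p,0,\dots,0,-q),$$
where $0\le k\le n$ and $p,q\geq 0$, with $p=0$ if $k=0$, and $q=0$ if $k=n$.

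Let $X=\{(x,\xi)\in V\times V^*:\langle x,\xi\rangle=1\}$, with the action $g(x,\xi)=(gx,g^{-T}\xi)$. The normal cycle of $K\in\mathcal K_o^n$ is the oriented Lipschitz manifold $N(K)=X\cap(K\times K^\circ)$. Let $\Gamma(K)=\{tz:z\in N(K),\ 0\le t\le1\}$. For admissible $\kappa$, define
$$Z_\kappa(K)=\operatorname{pr}\int_{\Gamma(K)}x^p\otimes(dx)^{\wedge k}\otimes(d\xi)^{\wedge(n-k)}\otimes\xi^q .$$
Here $\operatorname{pr}$ projects $\mathrm{Sym}^pV\otimes\Lambda^kV\otimes\Lambda^{n-k}V^*\otimes\mathrm{Sym}^qV^*$ onto its top component $W_\kappa$.

**Theorem A.** *A basis of the space of continuous equivariant valuations $\mathcal K_o^n\to W_\lambda$ is given by the $Z_\kappa$ with $\kappa\equiv\lambda$ admissible, together with the constant valuation if $\lambda\equiv0$.*

**Theorem B.** *If $\lambda_2>\lambda_{n-1}$, then every continuous equivariant Minkowski valuation on $\mathcal K_o^n$ with values in the convex bodies of $W_\lambda$ takes only single points as values.*

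Together with the examples of [HW], this gives the following table for $n\geq3$. A bracket is $1$ if its condition holds and $0$ otherwise.

| Highest weight | Dimension in Theorem A | Minkowski valuations |
|---|---|---|
| $0$ | $3$ | some are not point-valued |
| $a\varpi_1+b\varpi_{n-1}\neq0$ | $[a\ne1]+[b\ne1]$ | some are not point-valued |
| $a\varpi_1+2\varpi_k+b\varpi_{n-1}$, $\ 2\le k\le n-2$ | $1$ | exactly $K\mapsto\{cZ_\kappa(K)\}$, $c\in\mathbb R$ |
| all others | $0$ | only $K\mapsto\{0\}$ |

So the question of Henkel and Wannerer has a negative answer in every dimension $n\ge4$, and the third row lists all counterexamples. Their condition becomes necessary once point-valued valuations are excluded.

The simplest new valuations have $p=q=0$. For smooth $K$ they are, up to normalization,
$$\int_K\Lambda^{n-k}\,\nabla^2\big(\tfrac12\|x\|_K^2\big)\,dx .$$
The cases $k=0,1,n-1,n$ give the volume of $K^\circ$, the Lutwak–Yang–Zhang matrices of $K^\circ$ and $K$, and the volume of $K$. For the intermediate $k$, this positive quadratic form is the squared support function of an ellipsoid in $\Lambda^kV$. In contrast, the table shows that there is no nonzero continuous equivariant Minkowski valuation into $\Lambda^kV$ for $2\le k\le n-2$. This is the case that motivated [HW].

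For the last theorem, let $CV$ and $CV_o$ be the Fréchet spaces of continuous real valuations on $\mathcal K^n$ and $\mathcal K^n_o$, with uniform convergence on compact sets. A valuation is *smooth* if it is given by integrating a smooth differential form over the normal cycle. It is *polynomial* if $x\mapsto\mu(K+x)$ is a polynomial of degree bounded independently of $K$.

**Theorem C.** *Smooth valuations are dense in $CV$ and in $CV_o$. Polynomial valuations are dense in $CV$.*

Theorem C lets us attach a differential form with distribution coefficients to every continuous valuation. Theorems A and B are proved by studying this form.

Two limits of scope should be noted. Theorem A assumes continuity, whereas [HP3] needs only measurability for symmetric tensors. Also, we do not list all Minkowski valuations in the second row of the table.

## 2. Smoothing continuous valuations

Let $\Sigma=\mathbb R^n\times S^{n-1}$, with contact form $\alpha_0=\langle u,dx\rangle$ and the natural action of the affine group. We identify $X$ with $\{\langle x,u\rangle>0\}\subset\Sigma$ by $\xi=u/\langle x,u\rangle$. On $X$ we use the invariant contact form $\alpha=\langle\xi,dx\rangle$.

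The normal cycle $N(K)\subset\Sigma$ is defined for all $K\in\mathcal K^n$. As a current it is a continuous valuation, with locally bounded mass, and it annihilates multiples of $\alpha_0$. It is equivariant under affine maps up to the sign of the determinant.

We use two published theorems.

* **McMullen's decomposition** [S, §6.3]. A continuous translation-invariant valuation is a sum of such valuations that are homogeneous of degrees $0,\dots,n$.
* **Alesker's representation theorem** [A2, §2 and §5.2]. Let $QV$ be the space of $\mu\in CV$ for which $K\mapsto[(t,x)\mapsto\mu(tK+x)]$ is a continuous map $\mathcal K^n\to C^n([0,1]\times\mathbb R^n)$. Give it the topology of locally uniform convergence of these maps. If $g\mapsto\mu\circ g$ is a smooth map from the affine group to $QV$, then $\mu$ is a smooth valuation.

The usual statement of the second theorem includes the integral of a smooth density over $K$. Stokes' theorem absorbs this term into the normal cycle integral.

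For a test function $\psi$ on the group of orientation-preserving affine maps, put
$$\mu_\psi(K)=\int\psi(g)\mu(gK)\,dg,$$
where $dg$ is a right Haar measure.

**Proposition 2.1.** *For every $\mu\in CV$, the valuation $\mu_\psi$ is smooth.*

Knoerr [K] proves related differentiability results on each fixed polytope. We need estimates that are uniform in the body.

*Proof.* Fix $R>0$ and $l\in\mathbb N$. We claim that for $K\subset RB$ and smooth $\rho$ supported in $RB$, the function
$$(t,x)\longmapsto\int\rho(y)\,\mu(tK+x+y)\,dy \tag{1}$$
is smooth on $[0,1]\times RB$, with $C^l$-norm at most $C\|\rho\|_{C^{l+n+3}}$. Here $C$ is independent of $K$ and $\rho$.

Give all valuations the value $0$ on the empty set. Without changing (1), we may replace $\mu$ by
$$K\longmapsto\int_{3R}^{3R+1}\mu(K\cap rB)\,dr .$$
This is a bounded valuation, and it vanishes on bodies that miss $(3R+1)B$. It is continuous by dominated convergence, because intersection with $rB$ is continuous at a given $K$ for all but one value of $r$.

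For $\zeta\in\mathbb R^n\setminus\{0\}$, put
$$\mu^\zeta(K)=\int e^{-i\langle\zeta,y\rangle}\mu(K+y)\,dy .$$
These continuous valuations are bounded on bodies in $RB$, uniformly in $\zeta$. They satisfy $\mu^\zeta(K+x)=e^{i\langle\zeta,x\rangle}\mu^\zeta(K)$.

We now convert $\mu^\zeta$ into a translation-invariant valuation. Write $K_s=K\cap\{\langle\zeta,\cdot\rangle\le s\}$. For any $b\ge h_K(\zeta)$, set
$$\varphi(K)=e^{-ib}\mu^\zeta(K)+i\int_{-\infty}^be^{-is}\mu^\zeta(K_s)\,ds .$$
Differentiation in $b$ shows that this does not depend on $b$. As above, $\varphi$ is a continuous valuation. It is translation-invariant because $(K+x)_s=K_{s-\langle\zeta,x\rangle}+x$.

This transformation can be inverted. With $I(s)=\int_{-\infty}^se^{-ir}\mu^\zeta(K_r)\,dr$, we have
$$e^{is}\varphi(K_s)=\mu^\zeta(K_s)+ie^{is}I(s).$$
The right side equals $(e^{is}I(s))'$ almost everywhere. Therefore
$$\mu^\zeta(K)=e^{ib}\varphi(K)-i\int_{-\infty}^be^{is}\varphi(K_s)\,ds. \tag{2}$$

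Let $\varphi=\sum_{k=0}^n\varphi_k$ be McMullen's decomposition, and take $b=R|\zeta|$. On bodies in $RB$ we have $|\varphi|\le C(1+|\zeta|)$. Interpolating the polynomial $t\mapsto\varphi(tK)$ on $[0,1]$ gives the same bound for each $\varphi_k$. Apply (2) to $tK$, with $tb$ in place of $b$:
$$\mu^\zeta(tK+x)=e^{i\langle\zeta,x\rangle}\sum_{k=0}^nt^k\Big(e^{itb}\varphi_k(K)-it\int_{-b}^be^{its}\varphi_k(K_s)\,ds\Big).$$
This holds for $t>0$, and by continuity for $t=0$. The right side is smooth in $(t,x)$, with $C^l$-norm at most $C(1+|\zeta|)^{l+2}$. By Fourier inversion, (1) is its integral over $\zeta$ against the suitably normalized Fourier transform of $\rho$. This proves the claim.

Now write an affine map as a linear map followed by a translation. Apply the claim to the translation variable and integrate over the linear part. This bounds every $C^l$-norm of $(t,x)\mapsto\mu_\psi(tK+x)$ on compact sets, locally uniformly in $K$, by a seminorm of $\psi$. These functions depend continuously on $K$ in $C^0$, hence in $C^n$ by Arzelà–Ascoli.

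Thus $\psi\mapsto\mu_\psi$ is a continuous linear map into $QV$. Since $\mu_\psi\circ g=\mu_{\psi(\,\cdot\,g^{-1})}$, the map $g\mapsto\mu_\psi\circ g$ is smooth. Alesker's theorem applies. ∎

*Proof of Theorem C.* As $\psi$ runs through an approximate identity, $\mu_\psi\to\mu$ in $CV$. Approximating the coefficients of a form by polynomials in $x$ then gives the density of polynomial valuations.

For $\mu\in CV_o$, define
$$\mu^{(\epsilon)}(K)=\mu(\operatorname{conv}(K\cup\epsilon B)),\qquad K\in\mathcal K^n. \tag{3}$$
The operation in (3) preserves convex unions. It also preserves the corresponding intersections, since it acts on support functions by $h\mapsto\max(h,\epsilon)$, and $h_{K\cap L}=\min(h_K,h_L)$ when $K\cup L$ is convex. So $\mu^{(\epsilon)}\in CV$. On any compact subset of $\mathcal K_o^n$ it equals $\mu$ for small $\epsilon$. Density in $CV_o$ follows. ∎

## 3. The differential of a continuous valuation

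For smooth valuations the following construction is due to Rumin [R] and Bernig–Bröcker [BB]. It uses two facts about a contact hyperplane $\mathcal H$, which is symplectic of dimension $2n-2$. Let $L$ be multiplication by the symplectic form.

* The map $L:\Lambda^{j-2}\mathcal H^*\to\Lambda^j\mathcal H^*$ is onto for $j\ge n$.
* An $(n-1)$-form in $\ker L$ that vanishes on all Lagrangian subspaces is zero (see [BB]).

Let $\mu=\int_{N(\cdot)}\omega$ be smooth. By the first fact, we can add a multiple of $\alpha_0$ to $\omega$ so that $\alpha_0\wedge d\omega=0$. Put $T_\mu=d\omega$.

We write $\mu(h_K)$ for $\mu(K)$. Let $h_s$, $0\le s\le1$, be a smooth path of support functions that are smooth on the sphere. Put $F(s,u)=(\nabla h_s(u),u)$. Stokes' theorem gives
$$\mu(h_1)-\mu(h_0)=\int_{[0,1]\times S^{n-1}}F^*T_\mu. \tag{4}$$
Since $F^*\alpha_0=\dot h_s\,ds$, the integrand vanishes wherever $\dot h_s$ does.

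Call a smooth support function *regular* if its Hessian at each $u\in S^{n-1}$ is positive definite on $u^\perp$. For a $C^2$-open set $\mathcal U$ of regular support functions and an open set $\Delta\subset S^{n-1}$, put
$$\Omega(\mathcal U,\Delta)=\{(\nabla h(u),u):h\in\mathcal U,\ u\in\Delta\}.$$
This set is open, because small linear functions can be added to $h$.

**Lemma 3.1.** *Let $T$ be a smooth closed $n$-form with $\alpha_0\wedge T=0$. Suppose that $\int F^*T=0$ for every segment $h+s\eta$ in $\mathcal U$ with $\operatorname{supp}\eta\subset\Delta$. Then $T=0$ on $\Omega(\mathcal U,\Delta)$.*

*Proof.* Write $T=\alpha_0\wedge\tau$. Since $T$ is closed, $L(\tau|_{\mathcal H})=0$. Differentiating along the segment gives $\int\eta\,F(0,\cdot)^*\tau=0$. So $\tau$ vanishes on the normal cycle of each $h\in\mathcal U$ over $\Delta$.

At a fixed point, the tangent spaces of these cycles are the graphs of an open set of symmetric operators. They therefore fill an open subset of the Lagrangian Grassmannian. By analyticity $\tau$ vanishes on all Lagrangian subspaces, so $\tau|_{\mathcal H}=0$. ∎

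In particular, $T_\mu$ depends only on $\mu$. A *generalized form* is a form with distribution coefficients. We use the weak topology on generalized forms.

**Proposition 3.2.** *The map $\mu\mapsto T_\mu$ extends uniquely to a continuous linear map from $CV$ to generalized $n$-forms on $\Sigma$, and from $CV_o$ to generalized $n$-forms on $X$. One has*
$$dT_\mu=0,\qquad\alpha_0\wedge T_\mu=0,\qquad T_{\mu\circ g}=\operatorname{sgn}(\det g)\,g^*T_\mu\quad(g\in\mathrm{GL}(n)).$$
*Moreover:*

(a) *Formula (4), integrated over $\operatorname{supp}\dot h$, holds whenever $T_\mu$ is smooth near $F(\operatorname{supp}\dot h)$.*

(b) *If $\mu(h)=\mu(k)$ for all $h,k\in\mathcal U$ with $\operatorname{supp}(h-k)\subset\Delta$, then $T_\mu=0$ on $\Omega(\mathcal U,\Delta)$.*

(c) *Let $h_1,h_2,k_1,k_2$ be smooth support functions. If the unordered pairs of germs $\{h_1,h_2\}$ and $\{k_1,k_2\}$ agree at every point of the sphere, then $\mu(h_1)+\mu(h_2)=\mu(k_1)+\mu(k_2)$.*

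*In particular, $T_\mu=0$ if and only if $\mu$ is constant.*

*Proof.* First consider $CV$. For fixed $\psi$, the linear map $\mu\mapsto T_{\mu_\psi}$ from $CV$ to smooth forms has closed graph, by (4) and Lemma 3.1. Hence it is continuous. For smooth $\mu$ we have $T_{\mu_\psi}=(T_\mu)_\psi$, where $T_\psi=\int\psi(g)g^*T\,dg$.

Fix $z\in\Sigma$ and a test $(n-1)$-form $\gamma$. The orbit map $g\mapsto gz$ is a surjective submersion. Lift $\gamma$ to the group using a cutoff with fibre integral $1$. This gives finitely many test functions $\psi_j$ and linear functionals $\ell_j$ on $\Lambda^nT_z^*\Sigma$ such that, for all smooth $T$,
$$\int T\wedge\gamma=\sum_j\ell_j\big(T_{\psi_j}(z)\big).$$
Thus $\mu\mapsto\int T_\mu\wedge\gamma$ is continuous on smooth valuations in the topology of $CV$. Theorem C and the weak sequential completeness of distributions give the extension.

The three identities in the statement, the identity $T_{\mu_\psi}=(T_\mu)_\psi$, and (c) all hold for smooth valuations and pass to the limit.

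For (a), apply (4) to $\mu_\psi$ and let $\psi$ run through an approximate identity. The forms $(T_\mu)_\psi$ converge locally uniformly wherever $T_\mu$ is smooth.

For (b), shrink $\mathcal U$ and $\Delta$ around given elements. The hypothesis then holds for $\mu\circ g$ for all $g$ near the identity, and so for $\mu_\psi$ when $\psi$ has small support. Apply Lemma 3.1 and pass to the limit.

For $\mu\in CV_o$, define $T_\mu=T_{\mu^{(\epsilon)}}$ on $\{\langle x,u\rangle>\epsilon\}$. Every point of this set lies on the normal cycle of a large ball containing $\epsilon B$ in its interior. So (b) shows that these definitions are compatible. After cutting off $\omega$, it also shows that they give $d\omega$ for a smooth valuation. Continuity and (a)–(c) are inherited from $CV$, and equivariance follows by density. ∎

We will use two further observations.

* The flip $(x,\xi)\mapsto(\xi,x)$ carries $N(K)$ to $N(K^\circ)$. By density, it carries $T_\mu$, up to sign, to the form of $K\mapsto\mu(K^\circ)$.
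* A generalized form that transforms under a Lie group by a character, or by a finite-dimensional representation, is smooth on every open orbit. Indeed, it equals a suitable regularization of itself over the group.

## 4. Proof of Theorem A

Let $\phi_\lambda\in W_\lambda^*$ be the coordinate of the highest weight vector. For lower triangular $b$,
$$\phi_\lambda\circ b=b^\lambda\phi_\lambda,\qquad b^\lambda:=\prod_ab_{aa}^{\lambda_a}.$$

### Independence

Integrating out the radial variable of $\Gamma(K)$ shows that $Z_\kappa$ is a smooth valuation. It is equivariant and homogeneous of degree $\sum_a\kappa_a$. Different $\kappa\equiv\lambda$ give different degrees. For $\lambda\equiv0$ these degrees are $\pm n$, while constants have degree $0$. It therefore suffices to prove $Z_\kappa\ne0$.

Up to a nonzero factor,
$$\phi_\kappa(Z_\kappa(K))=\int_{\Gamma(K)}x_1^p\,\xi_n^q\;dx_1\wedge\dots\wedge dx_k\wedge d\xi_{k+1}\wedge\dots\wedge d\xi_n .$$
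Let $f_0(t)=t^2/2$ for $t\geq0$ and $f_0(t)=t^2$ for $t<0$. Put $f(x)=\sum_af_0(x_a)$ and $K=\{f\le1/2\}$. Then $\Gamma(K)$ is the graph of the Lipschitz map $\nabla f$ over $K$, and the integral becomes
$$\int_Kx_1^p\,f_0'(x_n)^q\prod_{a>k}f_0''(x_a)\,dx .$$
By homogeneity, this is a positive multiple of the integral of the same function against $e^{-f}$ over $\mathbb R^n$. The latter is a product of one-dimensional integrals. All factors are positive, except possibly two. These are positive multiples of
$$1+(-1)^p2^{-(p+1)/2}\qquad\text{and}\qquad1+(-1)^q2^{(q+1)/2}.$$
Neither vanishes, so $Z_\kappa\neq0$.

### The upper bound

We count dimensions in the Rumin complex, as Alesker, Bernig and Schuster [ABS] did for translation-invariant valuations and the rotation group.

Let $\mathcal C^j$ be the space of equivariant $W_\lambda$-valued $j$-forms on $X$, and put
$$\mathcal J^j=\{T\in\mathcal C^j:\alpha\wedge T=0,\ d\alpha\wedge T=0\}.$$
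Then $d\mathcal J^j\subset\mathcal J^{j+1}$. Let $\mathcal Z$ be the space of closed forms in $\mathcal J^n$.

The group $\mathrm{SL}(n)$ is transitive on $X$. So if $\mu$ is a continuous equivariant valuation, then $T_\mu$ is smooth and lies in $\mathcal Z$. The kernel of $\mu\mapsto T_\mu$ consists of the invariant constants. It remains to bound $\dim\mathcal Z$.

At $(e_n,e_n)\in X$, the stabilizer is $\mathrm{SL}(n-1)$ and $\mathcal H=U\oplus U^*$, where $U=\mathbb R^{n-1}$. By the Lefschetz decomposition, the kernel of $L$ on $\Lambda^{n-1+j}\mathcal H^*$ is isomorphic to the space of primitive forms of degree $n-1-j$. This self-dual module is the sum, over $a+b=n-1-j$, of the trace-free parts of $\Lambda^aU\otimes\Lambda^bU^*$. These are irreducible, with highest weights $(1^a,0^j,(-1)^b)$.

The classical branching rule states that $W_\kappa|_{\mathrm{GL}(n-1)}$ is the multiplicity-free sum of the modules whose highest weights $\beta$ satisfy
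$$\kappa_a\ge\beta_a\ge\kappa_{a+1}\qquad(1\le a\le n-1). \tag{5}$$
Hence $\dim\mathcal J^{n+j}$ is the number of pairs $(\kappa,\beta)$ satisfying (5), where $\kappa\equiv\lambda$ and $\beta\in\{1,0,-1\}^{n-1}$ has exactly $j$ zeros. If $\lambda\equiv0$, this gives $\dim\mathcal J^n=2$, as required.

Now let $\lambda\not\equiv0$. Take bases $Y_a,Y^a$ of $\mathfrak{sl}(n)$ that are dual for the Killing form. The operator $P=\sum_a\iota_{Y_a}\mathcal L_{Y^a}$ preserves $\mathcal C^\bullet$. By Cartan's formula, $dP+Pd$ acts on $\mathcal C^\bullet$ as the Casimir operator of $W_\lambda$, which is a nonzero scalar. So $\mathcal C^\bullet$ is exact.

It follows that
$$0\to\mathcal Z\to\mathcal J^n\to\mathcal J^{n+1}\to\dots\to\mathcal J^{2n-1}\to0$$
is exact. Indeed, let $T\in\mathcal J^j$ be closed, with $j\ge n+1$, and write $T=d\gamma$ with $\gamma\in\mathcal C^{j-1}$. Surjectivity of $L$ and complete reducibility give $\gamma'\in\mathcal C^{j-3}$ such that $\gamma-d(\alpha\wedge\gamma')$ is a multiple of $\alpha$. We may therefore assume $\alpha\wedge\gamma=0$. Differentiating gives $d\alpha\wedge\gamma=\alpha\wedge T=0$, so $\gamma\in\mathcal J^{j-1}$.

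Taking the alternating sum of dimensions, we obtain
$$\dim\mathcal Z=\sum_{\kappa\equiv\lambda}\ \prod_{a=1}^{n-1}e\big([\kappa_{a+1},\kappa_a]\big),\qquad e(I)=[1\in I]-[0\in I]+[-1\in I].$$
If $I\ne\{0\}$ has $0$ as an endpoint, then $e(I)=0$. Since $\kappa\ne0$, the product therefore vanishes whenever $\kappa$ has a zero entry. If $\kappa$ has no zero entry, the $a$-th factor is $1$ when $\kappa_{a+1}\le1$ and $\kappa_a\ge-1$, and is $0$ otherwise.

So the product is $1$ for admissible $\kappa$ and $0$ for all other $\kappa$. This proves Theorem A. ∎

## 5. Valuations that transform by a character

Let $D_a(t)$ be the diagonal matrix that multiplies the $a$-th coordinate by $t>0$.

**Lemma 5.1.** *Let $\mu\in CV_o$, let $H$ be a linear subspace, and let $\Omega\subset X$ be open. Suppose that $T_\mu$ vanishes on $\Omega\setminus\{\xi\in H\}$.*

(a) *If $\Omega=X$, then $\mu(K)$ depends only on $h_K|_H$, that is, on the orthogonal projection of $K$ onto $H$.*

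(b) *If $H=e_n^\perp$ and $\Omega$ is invariant under all $D_n(t)$, then $D_n(t)^*T_\mu=T_\mu$ on $\Omega$.*

By polarity, there are corresponding statements for $\{x\in H\}$, with sections in place of projections. We will use them for $H=e_1^\perp$ and $D_1(t)$.

*Proof.* We first prove the following statement.

(∗) *Let $h,k$ be smooth positive support functions. Suppose that $[\nabla h(u),\nabla k(u)]\times\{u\}$ misses $\operatorname{supp}T_\mu$ whenever $k(u)\ge h(u)$. Then $\mu(\max(h,k))=\mu(h)$.*

Choose a smooth convex $\theta$ with $\theta(t)=\max(1,t)$ for $|t-1|\geq\delta$. The function $(a,b)\mapsto a\theta(b/a)$ is sublinear and non-decreasing in each positive variable. So $\hat h=h\,\theta(k/h)$ is a smooth support function. With $t=k/h$,
$$\nabla\hat h=(\theta-t\theta')\nabla h+\theta'\nabla k .$$
This lies within $O(\delta)$ of the segment $[\nabla h,\nabla k]$. Also, $\hat h-h$ is supported in $\{k\ge(1-\delta)h\}$.

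By compactness, for small $\delta$ the linear path from $h$ to $\hat h$ has $F(\operatorname{supp}\dot h)$ disjoint from $\operatorname{supp}T_\mu$. Proposition 3.2(a) gives $\mu(\hat h)=\mu(h)$. Letting $\delta\to0$ proves (∗).

(a) Suppose $h=k$ on $H$. Approximate $h$ strictly from above and $k$ strictly from below by smooth support functions. Then (∗) and continuity give $\mu(\max(h,k))=\mu(h)$. By symmetry, $\mu(h)=\mu(k)$.

(b) Write a given point of $\Omega$ as $(\nabla h_0(u_0),u_0)$, with $h_0$ regular and positive. Choose a convex $C^2$-neighbourhood $\mathcal U$ of $h_0$ and an open cap $\Delta\ni u_0$ such that $\Omega(\mathcal U,\Delta)\subset\Omega$. Then
$$\mu(h)=\mu(k)\quad\text{if }h,k\in\mathcal U\text{ agree on }H\text{ and outside }\Delta. \tag{6}$$
To see this, apply (∗) to $(1+\epsilon)h$ and $k$, let $\epsilon\to0$, and use symmetry.

Choose caps $u_0\in\Delta_2\Subset\Delta_1\Subset\Delta$ and $\chi\in C_c^\infty(\Delta)$ with $\chi=1$ on $\Delta_1$. For $g=D_n(t)$, put
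$$h^g=h\circ g,\qquad\tilde h=h+\chi\,(h^g-h).$$
Note that $h^g=h$ on $H$. If $t$ is near $1$ and $h$ lies in a smaller neighbourhood $\mathcal U_1$ of $h_0$, then $\tilde h\in\mathcal U$. So $\mu(\tilde h)=\mu(h)$ by (6).

Let $h,k\in\mathcal U_1$ with $\operatorname{supp}(h-k)\subset\Delta_2$. On $\Delta_1$ we have $\tilde h=h^g$ and $\tilde k=k^g$. Outside a compact subset of $\Delta_1$ we have $h^g=k^g$ and $\tilde h=\tilde k$. Proposition 3.2(c) gives $\mu(h^g)+\mu(\tilde k)=\mu(k^g)+\mu(\tilde h)$. Therefore
$$(\mu\circ g-\mu)(h)=(\mu\circ g-\mu)(k).$$
By Proposition 3.2(b), $g^*T_\mu=T_\mu$ on $\Omega(\mathcal U_1,\Delta_2)$ for all $t$ near $1$. Thus the Lie derivative of $T_\mu$ along the flow $D_n$ vanishes near every point of $\Omega$. This proves (b). ∎

**Proposition 5.2.** *Let $m\ge2$ and $\lambda_1\ge\dots\ge\lambda_m\ge1$. Let $\nu\neq0$ be a continuous real valuation on $\mathcal K_o^m$ with $\nu(bK)=|b^\lambda|\,\nu(K)$ for all lower triangular $b\in\mathrm{GL}(m)$. Then $\lambda=(p,1,\dots,1)$ for some $p$, and*
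$$\nu(K)=c\int_K|x_1|^{p-1}\,dx .$$

*Proof.* Put $T=T_\nu$, $p=\lambda_1$ and $r=\lambda_m$. The set $O=\{x_1\xi_m\ne0\}\subset X$ is the orbit of $z=(e_1,e_1+e_m)$ under the lower triangular group. Its subset $O^+=\{x_1>0,\ \xi_m>0\}$ is the orbit of $z$ under the identity component.

*The restriction $T|_{O^+}$ determines $\nu$.* Suppose it vanishes. Then $T|_O=0$. Lemma 5.1(b) shows that $T$ is $D_m(t)$-invariant on $\{x_1\ne0\}$. Since $D_m(t)^*T=t^rT$, it vanishes there. The polar version of the lemma now gives $T=D_1(t)^*T=t^pT$ on $X$. So $T=0$, and $\nu$ is constant. The transformation law forces this constant to be zero.

*The form of $T|_{O^+}$.* We now know that $T(z)\neq0$. A basis of $T_z^*X$ is
$$\alpha,\ dx_2,\dots,dx_m,\ d\xi_2,\dots,d\xi_m.$$
For $1<a<m$, the map $D_a(t)$ fixes $z$. It multiplies $dx_a$ by $t$ and $d\xi_a$ by $t^{-1}$, and it fixes the other basis elements. It multiplies $T(z)$ by $t^{\lambda_a}$, where $\lambda_a\geq1$.

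Hence $\lambda_a=1$, and each monomial of the $m$-form $T(z)$ contains $dx_a$ but not $d\xi_a$. Each monomial also contains $\alpha$. The one remaining factor is $dx_m$ or $d\xi_m$. Put
$$\sigma=\sum_{a<m}(-1)^{a-1}x_a\,dx_1\wedge\dots\wedge\widehat{dx_a}\wedge\dots\wedge dx_{m-1}.$$
Then there are constants $A,A'$ such that, on $O^+$,
$$T=A\,x_1^{p-1}\xi_m^{1-r}\,dx_1\wedge\dots\wedge dx_m+A'\,x_1^{p-1}\xi_m^{-1-r}\,\alpha\wedge\sigma\wedge d\xi_m. \tag{7}$$
Indeed, both forms on the right transform by $b^\lambda$, and at $z$ they are the two possible monomials.

*Continuity forces $A'=0$.* Take a nonzero smooth $\eta\ge0$ on $S^{m-1}$, supported in $\{v_1>0,v_m>0\}$, and extend it $1$-homogeneously. Choose it so small that $k_s(v)=|v|+s\eta(v)$ is a support function for $0\le s\le1$. Writing $u=(u',u_m)$, put
$$h_{\epsilon,s}(u)=|u|+k_s(\epsilon u',u_m).$$
As $\epsilon\to0$, this tends to $|u|+|u_m|$ for every $s$.

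Parametrize normal directions by $u=(v',\epsilon v_m)$, with $v\in S^{m-1}$. Then $h_{\epsilon,s}(u)=|u|+\epsilon k_s(v)$, and the map $F$ is given by $x=\nabla h_{\epsilon,s}(u)$ and $\xi=u/h_{\epsilon,s}(u)$. On $[0,1]\times\operatorname{supp}\eta$ we have, with error bounds in $C^1$,
$$x'=\frac{v'}{|v'|}+O(\epsilon),\qquad x_m=O(1),\qquad\xi_m=\epsilon\Big(\frac{v_m}{|v'|}+O(\epsilon)\Big),$$
$$F^*\alpha=\epsilon\,\eta(v)\Big(\frac1{|v'|}+O(\epsilon)\Big)ds .$$
In particular, $F$ maps this set into $O^+$.

On $X$, the form $dx_1\wedge\dots\wedge dx_m$ equals $\alpha\wedge\iota_x(dx_1\wedge\dots\wedge dx_m)$. So the first term of (7) pulls back to $O(\epsilon^{2-r})$. The second pulls back to $A'\epsilon^{1-r}$ times
$$\eta(v)\,w(v)\;ds\wedge\sigma(v'/|v'|)\wedge d(v_m/|v'|)+O(\epsilon),$$
where $w>0$. The form $\sigma(v'/|v'|)\wedge d(v_m/|v'|)$ is a volume form on the hemisphere $\{v_1>0\}$. Proposition 3.2(a) therefore gives
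$$\nu(h_{\epsilon,1})-\nu(h_{\epsilon,0})=\epsilon^{1-r}\big(c_0A'+O(\epsilon)\big),\qquad c_0\ne0 .$$
The left side tends to $0$, and $r\ge1$. Hence $A'=0$ and $A\neq0$.

Finally, $x_1,\dots,x_m,\xi_2,\dots,\xi_m$ are coordinates on $O^+$, so $dT=0$ forces $r=1$. The valuation $A\int_K|x_1|^{p-1}dx$ has the same transformation law as $\nu$ and the same form on $O^+$. By the first step it equals $\nu$. ∎

## 6. Proof of Theorem B

Assume $\lambda_2>\lambda_{n-1}$, so that $n\geq4$. Suppose that a continuous equivariant Minkowski valuation $\Phi$ is not point-valued. Replacing $\Phi K$ by $\Phi K+(-\Phi K)$, we may assume that $\Phi$ is nonzero and has origin-symmetric values.

For $\phi\in W_\lambda^*$, put $\mu^\phi(K)=h_{\Phi K}(\phi)$. The map $\phi\mapsto\mu^\phi$ is continuous into $CV_o$, and
$$\mu^{t\phi}=|t|\,\mu^\phi,\qquad\mu^\phi\circ g=\mu^{\phi\circ g}.$$
Let $\mu=\mu^{\phi_\lambda}$. Then
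$$\mu(bK)=|b^\lambda|\,\mu(K)\qquad\text{for lower triangular }b\in\mathrm{SL}(n). \tag{8}$$
By irreducibility, there are $g_j\in\mathrm{SL}(n)$ such that the $\phi_\lambda\circ g_j$ form a basis of $W_\lambda^*$. So, for a fixed norm on $W_\lambda$,
$$\|\Phi K\|:=\max_{w\in\Phi K}|w|\le C\sum_j\mu(g_jK). \tag{9}$$
In particular, $\mu\ne0$.

### Step 1. The form $T_\mu$ vanishes on $O=\{x_1\xi_n\neq0\}$

Let $G=\mathrm{SL}(n-2)$ act on the coordinates $2,\dots,n-1$. Let $M\subset W_\lambda^*$ be the $G$-module generated by $\phi_\lambda$. It is irreducible, and $\dim M>1$ because $\lambda_2>\lambda_{n-1}$.

Let $Q$ be the group of lower triangular matrices in $\mathrm{SL}(n)$ that have positive diagonal and a scalar middle $(n-2)\times(n-2)$ block. Conjugation by $G$ preserves $Q$ and the diagonal entries of its elements. Hence $\phi\circ b=b^\lambda\phi$ for all $\phi\in M$ and $b\in Q$.

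The group $Q$ has four orbits on $O$, all open, and each contains a point fixed by $G$. To see this, use the first column to make $x$ a multiple of $e_1$. Then use the last row to clear $\xi_2,\dots,\xi_{n-1}$. Finally, scale $x_1$ and $\xi_n$ to $\pm1$.

It follows that the forms $T_{\mu^\phi}|_O$, for $\phi\in M$, are smooth and lie in a finite-dimensional space. Let $z$ be one of the four points just found. Then
$$\Theta:M\to\Lambda^nT_z^*X,\qquad\Theta(\phi)=T_{\mu^\phi}(z),$$
is continuous. It satisfies $\Theta(t\phi)=|t|\Theta(\phi)$ and $\Theta(\phi\circ g)=g^*\Theta(\phi)$ for $g\in G$.

The vector $\phi_\lambda$ spans an extreme weight space of $M$. So there are a diagonal one-parameter subgroup $a_s$ of $G$, a number $c$, and a nonzero linear functional $\ell$ on $M$ such that
$$e^{-cs}\,\phi\circ a_s\longrightarrow\ell(\phi)\,\phi_\lambda\qquad(s\to\infty).$$
Applying $\Theta$ gives $e^{-cs}a_s^*\Theta(\phi)\to|\ell(\phi)|\,\Theta(\phi_\lambda)$. The operators $a_s^*$ are simultaneously diagonalizable with positive eigenvalues. So the limit equals $\Pi\Theta(\phi)$, where $\Pi$ is the projection onto their $e^{cs}$-eigenspace. Consequently,
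$$|\ell(\phi\circ g)|\;\Theta(\phi_\lambda)=\Pi\,g^*\Theta(\phi)\qquad(g\in G,\ \phi\in M).$$

The right side is smooth in $g$. The hyperplane $\ker\ell$ is not $G$-invariant, so for some $\phi\in\ker\ell$ the function $g\mapsto\ell(\phi\circ g)$ has nonzero derivative at the identity. Its absolute value is not differentiable there. Hence $\Theta(\phi_\lambda)=0$, which proves Step 1.

### Step 2. Separating projections from sections

Put $d_a=\sum_j\lambda_j-n\lambda_a$. Then $d_1<0<d_n$. Any valuation satisfying (8) also satisfies
$$\mu(D_a(t^n)K)=t^{-d_a}\mu(tK).$$
So it is $D_a$-invariant exactly when it is homogeneous of degree $d_a$. The same equivalence holds for its form on any open set invariant under positive diagonal matrices.

By Step 1 and Lemma 5.1(b), $T_\mu$ is homogeneous of degree $d_n$ on $\{x_1\ne0\}$ and of degree $d_1$ on $\{\xi_n\ne0\}$. Define
$$\mu^+(K)=\frac{\mu(2K)-2^{d_1}\mu(K)}{2^{d_n}-2^{d_1}},\qquad\mu^-=\mu-\mu^+ .$$
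Both satisfy (8). The form of $\mu^+$ is supported in $\{\xi_n=0\}$, and that of $\mu^-$ in $\{x_1=0\}$.

By Lemma 5.1(a), $\mu^+$ is $D_n$-invariant and $\mu^-$ is $D_1$-invariant. They are therefore homogeneous of degrees $d_n$ and $d_1$. In particular,
$$\mu^+(K)=\lim_{t\to\infty}t^{-d_n}\mu(tK)\ge0. \tag{10}$$

We may assume $\mu^+\ne0$. Otherwise, let $J$ reverse the order of the coordinates, replace $\Phi$ by $K\mapsto\Phi(JK^\circ)$, and twist the representation by $g\mapsto Jg^{-T}J$. This replaces $\lambda$ by $(-\lambda_n,\dots,-\lambda_1)$. It preserves the hypothesis and exchanges the components of positive and negative degree.

### Step 3. Identifying $\mu^+$

Normalize $\lambda_n=0$, and let $m$ be the number of nonzero entries of $\lambda$. Then $2\le m\le n-1$.

The copy of $\mathrm{SL}(n-m)$ acting on the last coordinates fixes $\phi_\lambda$, and hence fixes $\mu^+$. The support of $T_{\mu^+}$ is invariant under this group and lies in $\{\xi_n=0\}$. It therefore lies in $\{\xi_{m+1}=\dots=\xi_n=0\}$.

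Let $\pi$ be the projection onto the first $m$ coordinates. Lemma 5.1(a) gives $\mu^+(K)=\nu(\pi K)$, where $\nu(K')=\mu^+(K'\times[-1,1]^{n-m})$. Every lower triangular $b\in\mathrm{GL}(m)$ extends to $\operatorname{diag}(b,1,\dots,1,1/\det b)\in\mathrm{SL}(n)$. So $\nu$ satisfies the hypotheses of Proposition 5.2. We obtain
$$\lambda=(p,1^{m-1},0^{n-m}),\qquad\mu^+(K)=c\int_{\pi K}|x_1|^{p-1}\,dx,\quad c>0. \tag{11}$$
Since $\lambda_2>\lambda_{n-1}$, we have $m\le n-2$.

### Step 4. A contradiction with convexity

The final obstruction is of the kind found by Busemann, Ewald and Shephard [BES] for intermediate projection functions.

Let $b_s\in\mathrm{SL}(n)$ add $sx_{n-1}$ to $x_1$ and $sx_n$ to $x_2$. Since $2\phi_\lambda=\phi_\lambda\circ b_s+\phi_\lambda\circ b_{-s}+O(s^2)$, sublinearity of $h_{\Phi K}$ gives
$$\mu(b_sK)+\mu(b_{-s}K)-2\mu(K)\ge-Cs^2\|\Phi K\|\qquad(|s|\le1).$$
Apply this to $tK$, divide by $t^{d_n}$, and let $t\to\infty$. By (9)–(11),
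$$\mu^+(b_sK)+\mu^+(b_{-s}K)-2\mu^+(K)\ge-C's^2, \tag{12}$$
with one constant $C'$ for all $K\in\mathcal K_o^n$ contained in $[-1,1]^n$. We construct bodies that violate (12).

Let $v_1,\dots,v_N$ be the vertices, in counterclockwise order, of a regular $N$-gon inscribed in the unit circle. Choose disjoint blocks of four consecutive vertices in $\{x_1\ge1/2\}$, so that the number of blocks tends to infinity with $N$. Assign the vectors $w_j=0,e_2,e_1,0$ to the four vertices of each block, in that order. Assign $w_j=0$ to all other vertices.

In the coordinates $(x_1,x_2,x_{n-1},x_n)$, take the convex hull of the points $(v_j,w_j)$ and the centred ball of radius $1/4$. Let $K_N$ be its product with $[-1,1]^{n-4}$. For $s$ near $0$,
$$\pi(b_sK_N)=P_s\times[-1,1]^{m-2},$$
where $P_s$ is the polygon with vertices $v_j+sw_j$.

By Green's theorem, $\int_{P_s}|x_1|^{p-1}dx$ is the sum over the edges of the integrals of $\frac1p|x_1|^{p-1}x_1\,dx_2$. Only the three edges inside each block move. The second derivative at $s=0$ of their total contribution is a polynomial in the four vertices of the block.

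If all four vertices equal a point $y$ with $y_1>0$, the three edges bound the negatively oriented triangle $(y,\ y+se_2,\ y+se_1)$. The second derivative is then $-y_1^{p-1}$. By uniform continuity, each block contributes at most $-2^{-p}$ when $N$ is large. Hence
$$\frac{d^2}{ds^2}\Big|_{s=0}\mu^+(b_sK_N)\longrightarrow-\infty\qquad(N\to\infty).$$
This contradicts (12) and proves Theorem B. ∎
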